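# Uniform Spanning Trees on Random Weighted Graphs in the Critical Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give the edges of the four-dimensional torus with $n$ vertices i.i.d. weights, assuming only that the edges of positive weight percolate. We show that the weighted uniform spanning tree has diameter of exact order $n^{1/2}(\log n)^{1/6}$, and that it rescales to the continuum random tree. We also show that loop-erased random walk among these weights on $\mathbb Z^4$ has length of order $R^2(\log R)^{-1/3}$ when it reaches distance $R$.

## 1. Introduction

### 1.1. Background and Main Results

On a finite connected graph with positive edge weights $(w_e)$, the weighted *uniform spanning tree* (UST) picks a spanning tree $T$ with probability proportional to $\prod_{e\in T}w_e$. By Wilson's algorithm [Wil96], its branches are loop-erased random walks (LERW).

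Consider first constant weights on a torus with $n$ vertices. In dimensions $d\ge5$ the diameter is of order $\sqrt n$ [MNS21], and the rescaled tree converges to Aldous' continuum random tree (CRT) [Ald91, Ald93, PR05, ANS24]. Dimension four is critical. Lawler [Law95] proved that loop erasure on $\mathbb Z^4$ retains a fraction of order $(\log R)^{-1/3}$ of the walk; see [LSW19] for the sharp form. Schweinsberg [Sch09] proved that distances between random vertices in the UST of the four-dimensional torus converge to those of the CRT, on a scale of order $n^{1/2}(\log n)^{1/6}$. For the infinite tree, see [HS23, Liu26].

Makowiec, Salvi and Sun [MSS23] asked how i.i.d. weights change this picture. For every positive weight law, they determined the diameter up to powers of $\log n$ on expanders and on boxes of dimension $d\ge5$. They also raised the questions of the exact order and of convergence to the CRT. In low dimensions, universality of the spatial limit of LERW is known for $d=2$ [YY11], and for percolation clusters and uniformly elliptic weights when $d=3$ [CCLS26]. These results do not concern the graph distance in the tree.

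We answer both questions on the torus in the critical dimension. Here the power of the logarithm is itself the quantity to be found. The earlier derivations of it use the independent increments of simple random walk, and the mixing condition behind [MSS23] fails.

Throughout, $\mu$ is a probability measure on $[0,\infty)$ with $\mu(0,\infty)>p_c(\mathbb Z^4)$, and the edge weights are i.i.d. with law $\mu$. We normalise the CRT so that the distance between two random points has density $xe^{-x^2/2}$.

**Theorem 1.1.** *Let $n=L^4$, and let $\mathcal T$ be the UST of the largest cluster of edges of positive weight in $(\mathbb Z/L\mathbb Z)^4$. Equip $\mathcal T$ with its graph distance $d$ and the uniform probability measure $\mathsf m$ on its vertices. There are deterministic numbers $s_L$, and constants $c,C>0$ depending only on $\mu$, such that*
$$c\,n^{1/2}(\log n)^{1/6}\le s_L\le C\,n^{1/2}(\log n)^{1/6}$$
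*and $(\mathcal T,d/s_L,\mathsf m)$ converges in law to the CRT in the Gromov–Hausdorff–Prokhorov (GHP) topology. This holds under the quenched law for almost every sequence of environments, and hence under the averaged law. In particular, $\operatorname{diam}(\mathcal T)/s_L$ converges in law to the diameter of the CRT.*

**Theorem 1.2.** *On $\mathbb Z^4$, let $\Gamma_R$ be the loop erasure of the weighted random walk from $0$, stopped on reaching distance $R$. There are $c,C>0$ such that, for almost every environment in which $0$ lies in the infinite cluster,*
$$cR^2(\log R)^{-1/3}\le \mathbf E|\Gamma_R|\le CR^2(\log R)^{-1/3}\qquad\text{for all large }R,$$
*where $\mathbf E$ is the quenched expectation. Moreover, both $|\Gamma_R|/\mathbf E|\Gamma_R|$ and its reciprocal are tight as $R\to\infty$.*

**Remark 1.3.** No moment of $w_e$ or $1/w_e$ is assumed. The theorems cover all the laws allowed in [MSS23], as well as supercritical Bernoulli percolation at every $p>p_c$.

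### 1.2. Proof Strategy

Our input on the walk is the Green function estimate of [ABDH13]. We avoid heat kernel estimates, which can be anomalous for these weights, and measure time only at a set of well-behaved vertices.

The central estimate is that a walk escapes from an LERW to distance $r$ with probability of order $(\log r)^{-1/3}$. Following Lawler [Law91, Law95], we begin with a third moment of the escape probability. It describes the capacity of the LERW, and it is of order $1/\log r$. We then show that, from one scale to the next, a moment of order $j$ is multiplied by $1-ju_k$ up to summable errors, where $u_k$ does not depend on $j$. We never compute $u_k$, since the third moment determines $\sum u_k$ up to a bounded error. Scales are decoupled by using both forward and backward loop erasure; for a related decoupling, see [Mas09].

For the tree, we show that adding branches makes hitting times decrease polynomially, which gives tightness. We identify the limit by cutting the walks into blocks and comparing with the complete graph, as in [PR05, Sch09]. Erasing loops backwards inside each block removes the need for cut times.

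### 1.3. Outline

Section 2 collects potential theory and estimates on the environment. Section 3 proves the escape estimate. Section 4 bounds the length of LERW and proves Theorem 1.2. Section 5 proves Theorem 1.1, and Section 6 records some limitations.

## 2. Preliminaries

We write $\mathbb P,\mathbb E$ for the law of the weights, and $\mathbf P,\mathbf E$ for walks and trees given the weights. Constants, including those in $\lesssim$ and $\asymp$, depend only on $\mu$ and on fixed exponents. The parameters $L$ and $k$ are large, $|x-y|$ is the sup-distance, and radii are rounded to integers. Paths are identified with their vertex sets when convenient.

### 2.1. Networks and loop erasure

Let $V$ be a finite network with an additional absorbing vertex $\partial$ that can be reached from everywhere. The walk $S$ jumps from $x$ to $y$ at rate $w(x,y)$. Let $g(x,y)=g(y,x)$ be the expected time it spends at $y$, and let $\tau_A$ be the hitting time of $A$. For $v\in A\subset V$, put
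$$e(v,A)=\sum_uw(v,u)\mathbf P_u(\tau_\partial<\tau_A),\qquad h(v,A)=\mathbf P_v(\tau_\partial<\tau_{A\setminus v}),\qquad \operatorname{Cap}(A)=\sum_{v\in A}e(v,A).$$
Thus $e(v,A)$ is the rate of excursions from $v$ that escape from $A$. Recall that capacity is increasing and subadditive, that $e(v,A)\le1/g(v,v)$, and that
$$u_A(x):=\mathbf P_x(\tau_A<\tau_\partial)=\sum_{v\in A}g(x,v)e(v,A).$$
Symmetry of $g$ gives $\sum_ye(y,A)u_{A\setminus v}(y)=\operatorname{Cap}(A\setminus v)$. Equivalently, $\operatorname{Cap}(A)-\operatorname{Cap}(A\setminus v)=e(v,A)h(v,A)$.

For a self-avoiding path $\eta$ starting at $v$, write $e(\eta)=e(v,\eta)$ and $h(\eta)=h(v,\eta)$. For $v\in\gamma$, let $\gamma_v$ be the part of $\gamma$ up to $v$, traversed backwards. Then
$$\operatorname{Cap}(\gamma)=\sum_{v\in\gamma}e(\gamma_v)h(\gamma_v).\tag{2.1}$$

Let $\mathrm{LE}$ denote chronological loop erasure, with $\partial$ omitted, and let $\oplus$ denote concatenation. The *backward erasure* $\mathrm{BLE}(\omega)$ is found by starting at the last vertex of $\omega$ and repeatedly moving to the vertex that precedes the first visit to the current one. We use two standard facts [Law91, Chapter 7].

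- **Reversibility.** There is a bijection on finite paths that preserves the endpoints and the multiset of steps, and that carries $\mathrm{LE}$ to $\mathrm{BLE}$.
- **Domain Markov property.** Given an initial segment of an LERW, the rest is the loop erasure of a walk from its tip, conditioned not to return to that segment.

For a self-avoiding path $\alpha$ from $x$ to $v$, let $g^\alpha=\mathbf E_x\int\mathbf 1\{\mathrm{LE}(S[0,s])=\alpha\}\,ds$. By reversibility, $g^\alpha$ is unchanged when $\alpha$ is reversed. Decomposing at the last visit to $v$ shows that $\mathrm{LE}(S)$ begins with $\alpha$ with probability $g^\alpha e(v,\alpha)$.

Fix a nonempty set $\mathcal G\subset V$, with uniform distribution $\pi$. The *duration* of a piece of the walk is the time it spends in $\mathcal G$. To *kill with mean $t$* is to stop the walk after an independent exponential duration of mean $t$. This amounts to joining each vertex of $\mathcal G$ to $\partial$ with conductance $1/t$. If these are the only edges at $\partial$ and $\gamma=\mathrm{LE}(S)$, the preceding paragraph gives, for any function $\Phi$ of paths,
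$$\mathbf E_\pi\sum_{v\in\gamma}\Phi(\gamma_v)=\frac t{|\mathcal G|}\sum_{v\in V}\mathbf E_v[e(\gamma)\Phi(\gamma)].\tag{2.2}$$

The next lemma adapts the symmetry argument of Lyons, Peres and Schramm [LPS03], which was applied to capacities in [HS23]. Put $\Theta=\max_{y\in\mathcal G}\sum_{z\in\mathcal G}g(y,z)^2$.

**Lemma 2.1.** *Let $\kappa$ be a self-avoiding path in $U\subset V$ that ends at the starting point of $S$. Let $\gamma$ be the maximal initial segment of $\mathrm{LE}(\kappa\oplus S)$ in $U$, and let $\Delta$ be the duration of $S$ until it leaves $U$. Then $\mathbf E\operatorname{Cap}(\gamma)\ge\mathbf E\Delta/(8\Theta)$. Moreover, for $t\ge\mathbf E\Delta$ and $\delta\in(0,1)$,*
$$\mathbf P\big(\operatorname{Cap}(\gamma)<\delta^7t/(8\Theta)\big)\le3\delta+\mathbf P(\Delta<\delta t).$$

*Proof.* Condition on the walk up to a time $s$ before it leaves $U$, and put $\Gamma=\mathrm{LE}(\kappa\oplus S[0,s])$. Let $J$ be the least index of $\Gamma$ visited from time $s$ onwards, and let $F$ be its conditional distribution function. Since $\gamma\supset\Gamma[0,J]$, we have $u_\gamma(S_s)\ge F(J)$. Also, $F(J)\le\varepsilon$ has conditional probability at most $\varepsilon$.

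Let $\nu$ be the occupation measure of $S$ in $\mathcal G$ until it leaves $U$. It follows that $\mathbf E\nu\{u_\gamma\le\varepsilon\}\le\varepsilon\mathbf E\Delta$, and hence that $\mathbf E\langle u_\gamma,\nu\rangle\ge\mathbf E\Delta/2$. The energy $\mathcal E=\sum_{y,z}g(y,z)\nu(y)\nu(z)$ satisfies $\mathbf E\mathcal E\le2\Theta\,\mathbf E\Delta$ by the Markov property. Cauchy–Schwarz gives $\langle u_\gamma,\nu\rangle^2\le\operatorname{Cap}(\gamma)\mathcal E$, and a second application proves the first claim.

For the second claim, Markov's inequality gives $\nu\{u_\gamma\le\delta^2\}\le\delta t/2$ and $\mathcal E\le2\Theta t/\delta$ with probability at least $1-3\delta$. If also $\Delta\ge\delta t$, then $\langle u_\gamma,\nu\rangle\ge\delta^3t/2$. ∎

### 2.2. Regular environments

Let $\mathcal C_\infty$ be the infinite cluster of edges of positive weight in $\mathbb Z^4$.

**Theorem 2.2** ([ABDH13, Theorem 1.2(a)]). *There are $c,C,\delta>0$ and random variables $R_x$, with $\mathbb P(x\in\mathcal C_\infty,R_x\ge u)\le Ce^{-cu^\delta}$, such that the Green function on $\mathbb Z^4$ satisfies*
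$$c|x-y|^{-2}\le g(x,y)\le C|x-y|^{-2}\qquad\text{for }x,y\in\mathcal C_\infty\text{ with }|x-y|\ge R_x\vee R_y.$$

We now work on the torus of side $L$. Put
$$\ell=\lceil(\log L)^{A_0}\rceil,\qquad t_0=L^2(\log L)^{1/2},$$
where $A_0$ is a large constant. Let $V$ be the set of vertices that are connected to distance $\ell$ by edges of positive weight. Write $B(x,R)=\{y\in V:|y-x|<R\}$, and let $g_D$ be the Green function of the walk killed outside $D$. For a large constant $K_0$, put
$$\mathcal G=\{v\in V:\ g_{B(v,\ell)}(y,v)\le K_0(1+|y-v|)^{-2}\text{ for all }y\}.$$
For suitable constants, including a small $\theta>0$, call the environment *regular* if the following hold.

- **(R1)** Let $D=B(x,R)$ with $R\le L/4$, and let $y,z\in D$. If $|y-z|\ge\ell$, then $g_D(y,z)\lesssim|y-z|^{-2}$. If $\theta R\ge\ell$ and $y,z\in B(x,\theta R)$, then $g_D(y,z)\gtrsim(\ell\vee|y-z|)^{-2}$.
- **(R2)** Every box of radius $R\in[\ell^2,L/2]$ contains at least $cR^4$ vertices of $\mathcal G$.

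The environment is regular with probability at least $1-L^{-10}$. To see this, view each box as a box in $\mathbb Z^4$. Finite clusters have exponentially decaying radii [Gri99, Chapter 8]. So, with probability at least $1-L^{-20}$, the set $V$ agrees with $\mathcal C_\infty$ in the box and all the $R_y$ there are at most $\ell$. The upper bound in (R1) is then immediate. The lower bound follows from $g_D(y,z)=g(y,z)-\mathbf E_yg(S_{\tau_{D^c}},z)$, together with the minimum principle when $|y-z|<\ell$.

For (R2), Theorem 2.2 and Borel–Cantelli show that $\sup_y(1+|y|)^2g(y,0)$ is almost surely finite on $\{0\in\mathcal C_\infty\}$. Hence $\mathbb P(v\in\mathcal G)\ge c$. These events have dependence range $O(\ell)$, so Hoeffding's inequality applies.

In a regular environment, $V$ is connected and is the largest cluster. We write $g^t$ and $\operatorname{Cap}^t$ for the network $V$ with killing of mean $t$.

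**Lemma 2.3.** *Suppose the environment is regular. Let $t\ge L^2$, and let $D=B(x,R)$ with $\ell^3\le R\le L/4$.*

*(a) A nonnegative harmonic function on $D$ has comparable maximum and minimum on $B(x,\theta R/2)$. For $R'\ge\ell^3$, the exit distributions of $D$ from any two points of $B(x,R')$ differ by at most $C(R'/R)^c$ in total variation.*

*(b) If $z\in\mathcal G$, then $g_D(y,z)\lesssim(1+|y-z|)^{-2}$. The duration until leaving $D$ has mean at most $CR^2$. From $x\in V$, it exceeds $cR^2$ with probability at least $c$.*

*(c) If $z\in\mathcal G$ or $|y-z|\ge\ell$, then $g^t(y,z)\lesssim(1+|y-z|)^{-2}+t/n$. If $|y-z|\le L/\log L$, then $g^t(y,z)\gtrsim(\ell\vee|y-z|)^{-2}$. There is $C_1$ such that $g^t\gtrsim t/n$ everywhere when $t\ge C_1L^2$.*

*(d) If $z\in V$ and $\ell\le\rho\le L/\log L$, then $\operatorname{Cap}^t(B(z,\rho))\lesssim\rho^2$. The killed walk from $y$ hits $B(z,\rho)$ with probability at most $C\rho^2((1+|y-z|)^{-2}+t/n)$. The same bounds hold without the term $t/n$ for the walk killed outside $D$, provided $B(z,\rho/\theta)\subset D$.*

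*Proof.* (a) By balayage, on $B(x,\theta R)$ the function equals $\sum_zg_D(\cdot,z)\nu(z)$, for a measure $\nu\ge0$ on the inner boundary of that box. Now apply (R1). Iteration gives the usual decay of oscillations.

(b) We have $g_D(y,z)\le g_{B(z,\ell)}(y,z)+\max_{|y'-z|\ge\ell}g_D(y',z)$, which gives the first bound. Summing over $z\in\mathcal G$ bounds the mean duration by $CR^2$, and Kac's formula then bounds its second moment by $CR^4$. From $x$, the mean is at least $cR^2$ by (R1) and (R2). Apply Paley–Zygmund.

(c) Let $\varphi=g^t(\cdot,z)$ and $\bar\varphi=\max_{|y-z|\ge L/8}\varphi(y)$. This maximum is attained at distance $L/8$ from $z$. From there, by (b), the walk is killed before leaving $B(z,L/4)$ with probability at least $cL^2/t$. Hence $\bar\varphi\le CL^{-2}+(1-cL^2/t)\bar\varphi$, so $\bar\varphi\lesssim t/n$. The upper bound follows from $\varphi\le g_{B(z,L/4)}(\cdot,z)+\bar\varphi$.

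With $D=B(z,L/4)$, the resolvent identity gives
$$g^t(y,z)\ge g_D(y,z)-t^{-1}\sum_{u\in\mathcal G}g_D(y,u)g_D(u,z)\ge g_D(y,z)-CL^{-2}\log L.$$
This proves the second bound.

Finally, $\sum_{y\in\mathcal G}\varphi(y)=t$, so $\bar\varphi\ge t/(2n)$ when $t/L^2$ is large. Consider a box of radius $L/16$ whose centre is at distance at least $L/8$ from $z$. On this box, $\varphi$ differs by at most $Ct^{-1}L^2(t/n)=CL^{-2}$ from the harmonic function with the same boundary values. Applying (a) along a bounded chain of such boxes gives $\varphi\ge c\bar\varphi-CL^{-2}$ outside $B(z,L/8)$. From inside that box, the walk exits alive with probability at least $1/2$. This proves the last bound.

(d) We have $1=\sum_yg^t(z,y)e(y,B(z,\rho))\gtrsim\rho^{-2}\operatorname{Cap}^t(B(z,\rho))$. The hitting bound follows from (c) and the formula for $u_A$. The proof in $D$ is the same. ∎

In particular, single vertices have capacity at most $C\ell^2$.

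### 2.3. Capacity of the range

**Lemma 2.4.** *Suppose the environment is regular and $L^2\le t\le t_0$. Let $\mathcal R$ be the range of the walk killed with mean $t$, from any starting point. For every $z$ and $\sqrt L\le\rho\le L$,*
$$\|\operatorname{Cap}^t(\mathcal R\cap B(z,\rho))\|_2\lesssim\frac{\rho^2+\rho^4t/n}{\log L}.\tag{2.3}$$
*Consequently, let $\sqrt L\le\rho_1\le\rho_2\le L$, and let $u$ be the probability, given $\mathcal R$, that an independent killed walk hits $\mathcal R\cap B(z,\rho_2)\setminus B(z,\rho_1)$. Then*
$$\Big\|\max_{y\in B(z,\rho_1/2)}u(y)\Big\|_2\lesssim\frac{1+\log(\rho_2/\rho_1)}{\log L}+\frac{t^2}{t_0^2}.\tag{2.4}$$

*Proof.* Put $m=\rho^2+\rho^4t/n$, and let $\nu$ be the occupation measure of the walk in $\mathcal G\cap B(z,2\rho)$. By Lemma 2.3(c) and Kac's formula, $\|\nu(V)\|_2\lesssim m$.

Suppose the walk has just hit $y\in B(z,\rho)$. For each $i$ with $L^{1/4}\le2^i\le\sqrt L/2$, consider the piece between its exits from $B(y,2^i)$ and $B(y,2^{i+1})$. By Lemma 2.3(b,c), this piece contributes at least $c$ to $g^t\nu(y):=\sum_{y'}g^t(y,y')\nu(y')$ with conditional probability at least $c$. Killing before the last of these exits has probability $O(1/L)$. Therefore $g^t\nu(y)<c\log L$ has conditional probability at most $L^{-c}$, for a sufficiently small $c$.

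Let $A'$ be the set of such exceptional $y$, and let $A$ be the rest of $\mathcal R\cap B(z,\rho)$. Then
$$c\log L\cdot\operatorname{Cap}^t(A)\le\sum_ye(y,A)g^t\nu(y)=\langle u_A,\nu\rangle\le\nu(V).$$
By Lemma 2.3(d) and subadditivity, $\mathbf E\operatorname{Cap}^t(A')\lesssim\ell^4mL^{-c}$. We also have $\operatorname{Cap}^t(A')\lesssim\rho^2(\log L)^2$ deterministically, by (d) or by $\operatorname{Cap}^t(V)\le L^2$. These bounds prove (2.3).

A dyadic shell of radius $\rho$ contributes at most $C(\rho^{-2}+t/n)\operatorname{Cap}^t(\mathcal R\cap B(z,2\rho))$ to $u(y)$. Summing over shells gives (2.4). ∎

## 3. Escape Probability Bounds

Put $r_k=2^{k^2}$ and $\lambda_k=2^{\lceil\sqrt k\rceil}$. We write $o_k$ for any quantity bounded in absolute value by $Ce^{-c\sqrt k}$.

For a self-avoiding path $\eta$ from $v$, let $\eta^r$ be its maximal initial segment in $B(v,r)$. Let $e_r(\eta)$ and $h_r(\eta)$ denote $e(\eta^r)$ and $h(\eta^r)$ in the network killed outside $B(v,r)$. Both decrease in $r$.

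For a walk $S$ from $v$, let $\sigma(r)$ be its exit time from $B(v,r)$. Define
$$\eta_k=\mathrm{LE}(S[0,\sigma(r_k\lambda_k)]),\qquad X_k=e_{r_k}(\eta_k)\wedge k^{4A_0+1},\qquad H_k=h_{r_k}(\eta_k).$$
We set $X_k=H_k=0$ if $v$ is not connected to distance $r_k\lambda_k$. For integers $i,j\ge0$ with $i+j\ge1$, put
$$\Psi^{ij}_k(v)=\mathbf E_v[X_k^iH_k^j],\qquad\psi_k^{ij}=\mathbb E\Psi_k^{ij}(0).$$
These definitions involve only the edges within distance $r_k\lambda_k$ of $v$, so $\psi^{ij}_k$ is the same on $\mathbb Z^4$ and on every sufficiently large torus. In a regular environment with $\log L\asymp k^2$, we have $e_{r_k}\lesssim\ell^2\lesssim k^{4A_0}$, so the truncation has no effect.

**Proposition 3.1.** *We have $\psi_k^{ij}\lesssim k^{-2(i+j)/3}$ for all $i,j$. Moreover, $\psi_k^{21}\asymp k^{-2}$ and $\psi_k^{10}\asymp\psi_k^{01}\asymp k^{-2/3}$.*

Since $k^2\asymp\log r_k$, the estimate for $\psi^{01}_k$ is the escape estimate announced in Section 1.2.

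Say that $S$ *backtracks from $r'$ to $r$* if it visits $B(v,r)$ after time $\sigma(r')$. If it does not, then $\mathrm{LE}(S[0,s])^r$ is the same for all $s\ge\sigma(r')$. In that case the loop erasure also does not return to $B(v,r)$ after leaving $B(v,r')$.

### 3.1. Comparison with the killed walk

**Lemma 3.2.** *Suppose the environment is regular, $r_{k+2}\le L<r_{k+3}$ and $L^2\le t\le t_0$. Let $\gamma$ be the loop erasure of the walk from $v\in V$, killed with mean $t$. Then*
$$\Psi_k^{ij}(v)-C\Big(\frac1k+\frac{t^2}{t_0^2}\Big)\Psi_{k-1}^{ij}(v)-o_k\ \le\ \mathbf E_v[e(\gamma)^ih(\gamma)^j]\ \le\ \Psi_k^{ij}(v)+o_k.$$

*Proof.* Write $\lambda=\lambda_k$. Let $\mathcal N$ be the event that $S$ is alive at time $\sigma(r_k\lambda)$ and does not backtrack

- from $r_{k-1}\lambda_{k-1}$ to $r_{k-1}$,
- from $r_k$ to $r_k/\lambda$, or
- from $r_k\lambda$ to $r_k$.

By Lemma 2.3, $\mathbf P(\mathcal N^c)=o_k$. All quantities involved are bounded by powers of $k$, so $\mathcal N^c$ contributes $o_k$. On $\mathcal N$ we have $e_{r_l}(\gamma)=X_l$ and $h_{r_l}(\gamma)=H_l$ for $l=k-1,k$.

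An escaping walk either reaches distance $r_k$ or is killed first. The second possibility has probability $O(r_k^2/t)$. By reversibility, it contributes at most $t^{-1}\sum_{z\in\mathcal G}g_B(z,v)/g_B(v,v)\lesssim\ell^2r_k^2/t$ to $e(\gamma)$, where $B=B(v,r_k)$. This proves the upper bound.

For the lower bound, consider an escape counted by $X_k$. On $\mathcal N$, it can fail to count for $e(\gamma)$ only if it hits $\gamma\setminus B(v,r_k/\lambda)$ or backtracks from $r_k$ to $r_k/\lambda$. Apply the Markov property when it reaches distance $r_{k-1}$. This gives
$$e(\gamma)\ge X_k-X_{k-1}(Z^*+o_k),\qquad h(\gamma)\ge H_k-H_{k-1}(Z^*+o_k),\tag{3.1}$$
where $Z^*$ is the maximal probability of hitting $\gamma\setminus B(v,r_k/\lambda)$ from distance $r_{k-1}$, and the bound for $h$ has the same proof. Thus, on $\mathcal N$,
$$e(\gamma)^ih(\gamma)^j\ge X_k^iH_k^j-(i+j)X_{k-1}^iH_{k-1}^j(Z^*+o_k).$$
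The variables $X_{k-1},H_{k-1}$ are determined at time $\sigma(r_{k-1}\lambda_{k-1})$. Given the walk up to that time, (2.4) bounds the mean of $Z^*$ by $C(1/k+t^2/t_0^2)$. ∎

### 3.2. Passing from one scale to the next

**Lemma 3.3.** *There are numbers $0\le u_k\lesssim1/k$, not depending on $i,j$, such that*
$$\psi^{ij}_{k+1}\le\big(1-(i+j)u_k+Ck^{-2}\big)\psi^{ij}_k+o_k,\tag{3.2}$$
$$\psi^{ij}_{k+1}\ge\psi^{ij}_k-\big((i+j)u_k+Ck^{-3/2}\big)\psi^{ij}_{k-1}-o_k.\tag{3.3}$$

*Proof.* Take $L=r_{k+2}$ and $v=0$. Irregular environments contribute $o_k$, and the variables $X_l,H_l$ vanish if $0\notin V$. So fix a regular environment with $0\in V$. Write
$$\lambda=\lambda_k,\qquad\rho_m=r_k\lambda^m,\qquad B_m=B(0,\rho_m),\qquad R=r_{k+1}\lambda_{k+1},\qquad\eta=\eta_{k+1}.$$
All walks are stopped on leaving $B(0,R)$. Killing with mean $L^2$ affects such a walk with probability $o_k$, so (2.4) applies up to errors $o_k$.

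*Step 1: definition of $u_k$.* Let $z$ be the lexicographically first vertex of $V$ within distance $\ell^2$ of $(\rho_3,0,0,0)$. For a self-avoiding path $\omega$ that ends outside $B(0,R)$, let $\beta(\omega)$ be its maximal final segment outside $B_4$. Let $\xi(\omega)$ be the part outside $B_5$ of the maximal initial segment of $\beta(\omega)$ in $B(0,r_{k+1})$.

Let $Z(\omega)$ be the probability that a walk from $z$ hits $\xi(\omega)$ before leaving $B(0,r_{k+1})\setminus B_2$. By Lemma 2.3(a,d),
$$\mathbf P_y\big(\text{hit }\xi(\omega)\text{ before leaving }B(0,r_{k+1})\big)=Z(\omega)+o_k\qquad\text{for all }y\in B(0,2\rho_3).\tag{3.4}$$

Let $\tilde S$ be a walk from $z$ stopped on leaving $B(0,R)\setminus B_2$, and put $\tilde Z=Z(\mathrm{LE}(\tilde S))$. Set $\tilde Z=0$ if $\tilde S$ ends in $B_2$, or if the construction is undefined in the given environment. Define $u_k=\mathbb E\mathbf E\tilde Z$.

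By (2.4), $\mathbb E\mathbf E\tilde Z^2\lesssim k^{-2}$, so $u_k\lesssim1/k$. The quenched law of $\tilde Z$ depends only on edges that do not meet $B_1$. It is therefore independent of $\Psi_k^{ij}(0)$ and $\Psi_{k-1}^{ij}(0)$.

*Step 2: decoupling.* Let $\alpha$ be the part of $\eta$ up to and including its first vertex outside $B_0$. We claim that the law of $Z(\eta)$ given $\alpha$ is within $o_k$ of the law of $\tilde Z$ in total variation.

Given $\alpha$, the rest of $\eta$ is the loop erasure of a walk $S^\alpha$ conditioned not to return to $\alpha$. By reversibility we may replace it by $\mathrm{BLE}(S^\alpha)$. The segment $\beta(\mathrm{BLE}(S^\alpha))$ is a function of $S^\alpha$ from its exit of $B_4$ onwards.

Once $S^\alpha$ has left $B_1$, the remaining conditioning is on an event of probability $1-o_k$, by Lemma 2.3(d). By Lemma 2.3(a), its path from the exit of $B_4$ onwards is therefore within $o_k$ in law of the corresponding path of a walk from $z$. Applying reversibility to the latter walk, which coincides with $\tilde S$ with probability $1-o_k$, proves the claim.

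*Step 3: the inequalities.* Let $\mathcal N$ be the event that $S$ makes none of the backtracks listed in Lemma 3.2 and does not backtrack from $\rho_5$ to $\rho_4$. Its complement has probability $o_k$. On $\mathcal N$, the variables $X_l,H_l$ for $l=k-1,k$ agree with functions of $\alpha$, and $\xi(\eta)=\eta^{r_{k+1}}\setminus B_5$.

On $\mathcal N$, the Markov property at distance $r_k$ and (3.4) give
$$X_{k+1}\le X_k(1-Z(\eta)+o_k),\qquad H_{k+1}\le H_k(1-Z(\eta)+o_k).$$
By Step 2,
$$\Psi^{ij}_{k+1}(0)\le\Psi_k^{ij}(0)\,\mathbf E(1-\tilde Z)^{i+j}+o_k.$$
Take expectations, using the independence in Step 1 and $(1-x)^m\le1-mx+m^2x^2$. This proves (3.2).

The proof of (3.1), now with killing outside $B(0,r_{k+1})$, gives on $\mathcal N$
$$X_{k+1}\ge X_k-X_{k-1}(Z(\eta)+Z'+o_k),$$
and likewise for $H$. Here $Z'$ is the maximal probability, from distance $r_{k-1}$, of hitting the range of $S$ in $B_5\setminus B(0,r_k/\lambda)$. Given $S$ up to time $\sigma(r_{k-1}\lambda_{k-1})$, the mean of $Z'$ is at most $C\log\lambda/\log L\lesssim k^{-3/2}$ by (2.4). Step 2 now yields
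$$\Psi^{ij}_{k+1}(0)\ge\Psi^{ij}_k(0)-\big((i+j)\mathbf E\tilde Z+Ck^{-3/2}\big)\Psi^{ij}_{k-1}(0)-o_k.$$
Taking expectations proves (3.3). ∎

### 3.3. Proof of Proposition 3.1

Write $y_k=\psi_k^{21}$. Take a regular environment with $L=r_{k+2}$, and kill with mean $t=L^2$. Then $\Theta\lesssim\log L$, so Lemmas 2.1 and 2.4 give $\mathbf E_\pi\operatorname{Cap}^t(\gamma)\asymp L^2/\log L$. By (2.1) and (2.2),
$$\sum_v\mathbf E_v[e(\gamma)^2h(\gamma)]\asymp n/k^2.$$
Apply Lemma 3.2 and average over the environment. We obtain $y_k\gtrsim k^{-2}$ and $y_k\lesssim k^{-2}+y_{k-1}/k$. By induction, $y_k\asymp k^{-2}$.

Now (3.3) gives $y_k-y_{k+1}\lesssim y_k/k$, and hence $y_{k-1}\le(1+C/k)y_k$. Substituting this back into (3.3),
$$y_{k+1}\ge(1-3u_k-Ck^{-3/2})y_k.$$
Put $U_k=\sum_{l<k}u_l$, with the sum starting at a large constant. It follows that $e^{-3U_k}\lesssim y_k\lesssim k^{-2}$.

Since $e^{U_k}\le k^C$, the additive errors in (3.2) remain summable after multiplication by $e^{(i+j)U_{k+1}}$. Therefore
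$$\psi_k^{ij}\lesssim e^{-(i+j)U_k}\lesssim k^{-2(i+j)/3}.$$
The remaining lower bounds follow from the Cauchy–Schwarz inequalities $y_k^2\le\psi_k^{10}\psi_k^{32}$ and $y_k^2\le\psi_k^{01}\psi_k^{41}$. ∎

## 4. Length of the Loop-Erased Walk

Put $a=(\log L)^{-1/3}$. Let $k_1$ be the largest $k$ with $r_k\lambda_k^2\le L^{1/100}$, and define $k_2$ by $r_{k_2+2}\le L<r_{k_2+3}$. Both are of order $\sqrt{\log L}$. Call a regular environment *typical* if the following hold.

- **(R3)** Every box $B$ of radius $\rho\in[L^{1/20},L/2]$ satisfies $\sum_{v\in B}\Psi^{ij}_{k_1}(v)\lesssim a^{i+j}\rho^4$ for $(i,j)=(1,0),(3,2)$.
- **(R4)** We have $\sum_v\Psi_k^{ij}(v)=(1+O(1/k))n\psi_k^{ij}$ for $k=k_2-1,k_2$ and $(i,j)=(1,0),(2,1)$.

The variables $\Psi_k^{ij}(v)$ are bounded by a power of $k$ and have dependence range $O(r_k\lambda_k)$. Each of the above sums splits into sums of at least $2^{ck}$ independent terms. By Proposition 3.1 and Hoeffding's inequality, the environment is typical with probability at least $1-2L^{-10}$.

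From now on the environment is typical, and all estimates are uniform over typical environments. Write $r=r_{k_1}$ and $\lambda=\lambda_{k_1}$.

### 4.1. A single box

**Lemma 4.1.** *Let $D=B(x,\rho)$ with $x\in V$ and $L^{1/5}\le\rho\le L/8$. Let $\kappa$ be a self-avoiding path ending at $x$, with at most $\rho^3$ vertices in $B(x,2\rho)$. Let $S$ start at $x$ and stop on leaving $D$, and put $\gamma=\mathrm{LE}(\kappa\oplus S)$. For $j\in\{0,2\}$,*
$$\mathbf E\sum_{v\in(\gamma\cap D)\setminus\kappa}\big(e_r(\gamma_v)h_r(\gamma_v)\big)^j\lesssim a^{2j+1}\rho^2.$$

*Proof.* Call $v$ *near* if it is within distance $L^{1/100}$ of $\kappa$ or of the boundary of the box, or within distance $L^{1/20}$ of $x$. There are at most $CL^{1/25}\rho^3$ near vertices. For any set $A$,
$$\sum_{v\in A}(1+|x-v|)^{-2}\lesssim|A|^{1/2}.$$
So by Lemma 2.3(d), near vertices contribute at most $C\ell^6L^{1/50}\rho^{3/2}$, which is negligible.

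Fix any other $v\in D$, and put $F=e_r^{j+1}h_r^j$. Decomposing at the last visit to $v$ bounds its contribution by
$$\mathbf E\int\mathbf 1\{S_s=v\}\,F\big(\mathrm{LE}(\kappa\oplus S[0,s])_v\big)\,ds.\tag{4.1}$$
Write $\kappa=(x_0,x_1,\dots)$ and $D_i=D\setminus\{x_0,\dots,x_{i-1}\}$. Let $c_i$ be the probability that $S$ hits $x_i$ while still in $D_i$. If $i$ is the least index of $\kappa$ visited by time $s$, then the new part of the loop erasure is $\mathrm{LE}(S[\tau_{x_i},s])$. Partitioning according to $i$ gives
$$g_D(x,v)=\sum_ic_i\,g_{D_i}(x_i,v).$$
By reversibility, the same partition turns (4.1) into
$$\sum_ic_i\,\mathbf E_v\int_0^{\tau_{D_i^c}}\mathbf 1\{S_s=x_i\}\,F(\mathrm{LE}(S[0,s]))\,ds.$$

The function $g_{D_i}(\cdot,x_i)$ is harmonic on $B(v,r\lambda^2)$. By Lemma 2.3(a), it is at most $Cg_{D_i}(v,x_i)$ within distance $r\lambda$ of $v$. Unless the walk from $v$ backtracks from $r\lambda$ to $r$, the value of $F$ in the integral is $X_{k_1}^{j+1}H_{k_1}^j$. Backtracking has probability $O(\lambda^{-2})$. Apply the Markov property at $\sigma(r\lambda)$, and also at the time of a backtrack. The $i$th expectation is then at most
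$$Cg_{D_i}(v,x_i)\big(\Psi_{k_1}^{j+1,j}(v)+o_{k_1}\big).$$
Thus (4.1) is at most $C|x-v|^{-2}(\Psi_{k_1}^{j+1,j}(v)+o_{k_1})$. Sum over dyadic shells, using (R3) and $o_{k_1}\ll a^5$. ∎

### 4.2. A uniform upper bound

**Lemma 4.2.** *From any starting point, the following holds with probability at least $1-L^{-20}$. For every $s$ such that $S[0,s]$ has duration $\Delta_s\le L^3$,*
$$|\mathrm{LE}(S[0,s])|\le Ca\Delta_s+L.$$

*Proof.* Put $\rho=L^{1/5}$. By Lemma 2.3(d), a walk killed with mean $L^3$ visits on average at most $C\ell^2\rho^2$ vertices of a given box of radius $2\rho$, wherever it starts. By the Markov property, this number has an exponential tail on that scale. The killed walk survives for duration $L^3$ with probability $e^{-1}$, independently of its path. Hence, with probability at least $1-L^{-30}$, the walk up to duration $L^3$ visits at most $\rho^3$ vertices of every such box.

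Cut the walk into steps, each ending when it reaches distance $\rho$ from the start of that step. Each step adds at most $C\rho^4$ vertices to the loop erasure. As long as the hypothesis of Lemma 4.1 holds, it adds at most $Ca\rho^2$ vertices in conditional mean. By Lemma 2.3(b), each step has duration at least $c\rho^2$ with conditional probability at least $c$.

Apply the maximal inequality to the two associated exponential supermartingales. With probability at least $1-L^{-30}$, the following hold simultaneously for all $N$:

- the first $N$ steps add at most $Ca\rho^2N+C\rho^4\log L$ vertices, counting only steps at which the hypothesis holds;
- their total duration is at least $c\rho^2N-C\rho^2\log L$.

Since $\rho^4\log L\ll L$, the lemma follows. ∎

### 4.3. Proof of Theorem 1.2

For each $R$, build a torus of side $L=8R$ from the weights in a fundamental domain centred at $0$. By Borel–Cantelli, almost surely these tori are typical for all large $R$. Lemma 4.1, with $j=0$ and $\kappa=(0)$, gives the upper bound on $\mathbf E|\Gamma_R|$.

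For the lower bound, apply Lemma 2.1 in the network killed outside $B(0,R)$, with $U=B(0,R/2)$ and $t=CR^2$. Here $\Theta\lesssim\log R$. We have $\mathbf P(\Delta<\delta t)\to0$ as $\delta\to0$, after $R\to\infty$. This follows by applying Lemma 2.3(b) to $m$ successive exits from boxes of radius $R/(4m)$, with $m$ large.

Thus, with probability tending to one as $\delta\to0$, the initial segment $\gamma$ of $\Gamma_R$ in $U$ satisfies
$$\operatorname{Cap}(\gamma)\gtrsim\delta^7a^3R^2,\qquad\sum_{v\in\gamma}\big(e(\gamma_v)h(\gamma_v)\big)^2\lesssim\delta^{-1}a^5R^2.$$
The second bound uses Lemma 4.1, Markov's inequality, and the inequalities $e\le e_r$ and $h\le h_r$. By (2.1) and Cauchy–Schwarz, $|\gamma|\gtrsim\delta^{15}aR^2$. This proves the remaining assertions. ∎

## 5. Proof of Theorem 1.1

With $k=k_2$, define
$$s_L=\sqrt n\,\frac{\psi_k^{10}}{(\psi_k^{21})^{1/2}}.$$
By Proposition 3.1, $s_L\asymp n^{1/2}(\log n)^{1/6}\asymp at_0$. It suffices to prove convergence along any sequence of typical environments, since the probabilities of being atypical are summable.

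Let $x_1,x_2,\dots$ be independent uniform vertices of $V$, and let $\mathcal T_m$ be the subtree of $\mathcal T$ spanned by $x_1,\dots,x_m$.

### 5.1. Hitting times and tightness

For nonempty $W\subset V$, let $f_W(y)$ be the expected duration of the walk from $y$ until it hits $W$. Put $f^*(W)=\max_yf_W(y)$.

**Lemma 5.1.** *Let $\gamma$ be the loop erasure of a walk from $x$ killed with mean $t\ge t_0$, or the path in $\mathcal T$ from $x$ to an independent vertex of law $\pi$. For $\delta\in(0,1)$,*
$$\mathbf P\big(f^*(\gamma)>C\delta^{-7}t_0\big)\le4\delta.$$

*Proof.* An exponential variable of mean $t$ is the sum of an independent geometric number of exponential variables of mean $t_0$. Condition on that number, and on the walk before the last summand. Apply Lemma 2.1 with $U=V$ and killing of mean $t_0$, for which $\Theta\lesssim\log L$. With probability at least $1-4\delta$, we obtain $\operatorname{Cap}^{t_0}(\gamma)\gtrsim\delta^7t_0/\log L$.

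On this event, Lemma 2.3(c) shows that a walk killed with mean $t_0$ hits $\gamma$ with probability at least $c\delta^7$, from any starting point. Hence $f^*(\gamma)\le t_0+(1-c\delta^7)f^*(\gamma)$, as required.

As $t\to\infty$, the UST of the killed network converges to $\mathcal T$, with $\partial$ attached at an independent vertex of law $\pi$. This gives the second case. ∎

**Proposition 5.2.** *For every $\varepsilon>0$,*
$$\lim_{m\to\infty}\limsup_{L\to\infty}\mathbf P\Big(\max_xd(x,\mathcal T_m)>\varepsilon s_L\Big)=0.$$

*Proof.* Each $x_i$ lies in $\mathcal G$ with probability at least $c$, so it suffices to use samples from $\pi$. Let $W_j$ be the subtree spanned by $j+2$ such samples. Fix $\delta>0$ and put $t_1=C\delta^{-7}t_0$. By Lemma 5.1, we may condition on $W_0$ and assume that $f^*(W_0)\le t_1$.

*Step 1: one new branch.* Let $W\supset W_0$, and put $\phi=\pi(f_W)/t_1$. Consider the network absorbed on $W$. Its Green function has operator norm at most $t_1$ on $\ell^2(\mathcal G)$. The resolvent identity and Lemma 2.3(c) therefore give
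$$\Theta\le4\max_{y\in\mathcal G}\sum_{z\in\mathcal G}g^{t_1}(y,z)^2\lesssim t_1^2/n.$$

Put $U=\{f_W>\phi t_1/4\}$. With probability at least $\phi/2$, the next sample $x$ has $f_W(x)\ge\phi t_1/2$. From such an $x$, the expected duration until leaving $U$ is at least $\phi t_1/4$. By Lemma 2.1, the initial segment $\gamma$ of the new branch in $U$ then has expected capacity at least $c\phi n/t_1$.

Since $\gamma\subset U$,
$$\pi(f_W-f_{W\cup\gamma})\ge\frac{\phi t_1}4\,\pi(u_\gamma)=\frac{\phi t_1}{4|\mathcal G|}\sum_{z\in\gamma}f_W(z)e(z,\gamma)\ge\Big(\frac{\phi t_1}4\Big)^2\frac{\operatorname{Cap}(\gamma)}n.$$
Thus a new branch decreases $\phi$ by at least $c\phi^4$ in expectation. By Jensen's inequality, the value of $\phi$ for $W_j$ has mean at most $Cj^{-1/3}$.

*Step 2: from averages to maxima.* Stop the walk after an exponential duration of mean $s$. Using $g^s\le g^{s\vee L^2}$ and $f_W\le t_1$, we get
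$$f_W(y)\le s+\frac Cs\sum_{z\in\mathcal G}\Big((1+|y-z|)^{-2}+\frac sn\Big)f_W(z)\le s+\frac{Ct_1L^2\phi^{1/2}}s+C\phi t_1.$$
Taking $s=t_1\phi^{1/4}$ gives $f^*(W)\lesssim t_1\phi^{1/4}$. Hence $\mathbf Ef^*(W_j)\lesssim t_1j^{-1/12}$.

*Step 3: chaining.* Given $W=W_j$, the path in $\mathcal T$ from any $x$ to $W$ is an LERW stopped at $W$. The duration of the underlying walk exceeds $2uf^*(W)$ with probability at most $2^{-u}$, for $u\in\mathbb N$. By Lemma 4.2 and a union bound, any $J\le n$ vertices satisfy
$$\mathbf E\big[\max d(x,W)\mid W\big]\lesssim af^*(W)\log(2J)+L.$$

Put $I=\lceil24\log_2\log L\rceil$. For $i\le i'<I$, apply this bound to $W_{2^{i'}}$ and the next $2^{i'}$ samples. Then apply it to $W_{2^I}$ and all vertices. Summing gives
$$\mathbf E\max_xd(x,W_{2^i})\lesssim at_1(i+1)2^{-i/12}+o(at_1).$$
Use Markov's inequality, and let $L\to\infty$, then $i\to\infty$, then $\delta\to0$. ∎

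### 5.2. Finite-dimensional distributions

**Proposition 5.3.** *For every $m$, the matrix $(d(x_i,x_j)/s_L)_{i,j\le m}$ converges in law to the distance matrix of $m$ independent points of the CRT.*

*Proof.* Put
$$t_*=C_1L^2,\qquad M=\lceil(\log L)^{1/3}\rceil,\qquad M'=\lceil(\log\log L)^2\rceil,\qquad b=Mt_*.$$
Let $Y$ be a walk from $\pi$ killed with mean $b$, and let $\Lambda=\mathrm{BLE}(Y)$. Let $p$ be the probability that an independent copy of $Y$ hits $\Lambda$, and put $N=p^{-1/2}$. We have $p=(b/|\mathcal G|)\mathbf E\operatorname{Cap}^b(\Lambda)$. By (2.1), (2.2), Lemma 3.2 and (R4),
$$\mathbf E|\Lambda|\sim\frac{bn}{|\mathcal G|}\psi^{10}_{k_2},\qquad p\sim\frac{b^2n}{|\mathcal G|^2}\psi^{21}_{k_2}.$$
Consequently,
$$N\asymp t_0/b\asymp(\log L)^{1/6},\qquad N\,\mathbf E|\Lambda|\sim s_L.\tag{5.1}$$

*Step 1: reduction to a forest.* Fix a large $K$. Let $\mathcal F$ be the UST of the network killed with mean $KNb$, with $\partial$ removed. Given the edges at $\partial$, it is the UST of $V$ with their endpoints identified. By negative association [FM92, BLPS01], we can couple so that $\mathcal F\subset\mathcal T$.

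By Wilson's algorithm and Lemma 5.1, the points $x_1,\dots,x_m$ lie in one component of $\mathcal F$ except with probability at most $Cm(\delta+\delta^{-7}/K)$. This can be made arbitrarily small by choosing $\delta$ and then $K$. When the points lie in one component, their distances in $\mathcal F$ and $\mathcal T$ agree. We next find the limit of their distances in $\mathcal F$, for fixed $K$. Constants below may depend on $m$ and $K$.

*Step 2: blocks.* Take independent unkilled walks from $x_1,\dots,x_m$. Cut each into *atoms* with independent exponential durations of mean $t_*$. Killing can be placed at the end of an atom whose index is geometric with mean $KNM$, independently of the walks.

Group the atoms into consecutive *blocks*. A block consists of $M'$ atoms followed by a *core*, which has an independent geometric number of atoms with mean $M$. An atom is *inner* if it lies in a core and is not among the first or last $M'$ atoms of that core. Two atoms are *distant* if they belong to different walks or if their indices differ by more than $M'$.

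We may restrict to the first $JN$ blocks of each walk, where the constant $J$ is eventually sent to infinity. We also allow constants to depend on $J$.

By Lemma 2.3(c), the endpoint of an atom has law at least $c\pi$, whatever its starting point. Thus $M'$ atoms bring the walk within $(1-c)^{M'}$ of $\pi$, and this error is smaller than every negative power of $\log L$. Up to a total variation error $o(1)$, the cores $Y_i$ are therefore independent copies of $Y$. Write $\Lambda_i=\mathrm{BLE}(Y_i)$.

By Lemma 2.3(c), every atom starts at any given vertex with probability $O(1/n)$. An atom with such a starting law hits a fixed set $A$ with probability at most $C(L^{-2}\operatorname{Cap}^{t_*}(A)+\ell^4|A|/n)$. By (2.3) and Lemma 2.3(d), two distant atoms therefore intersect with probability $O(1/\log L)$. Also by (2.3), a core intersects two specified other cores with probability $O((b/t_0)^4)=O(N^{-4})$.

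It follows that, with probability tending to one:

1. Every core has more than $2M'$ atoms.
2. Distant atoms intersect only if both are inner and they lie in different blocks. We then call these blocks *partners*.
3. No block has two partners.
4. No block in which killing occurs has a partner.

Indeed, since $NM\asymp\sqrt{\log L}$, the respective failure probabilities are $O(NM'/M)$, $O(M'/M+1/N)$, $O(1/N)$ and $O(1/N)$, up to the mixing error. For the last estimate, the expected number of atoms in blocks with partners is $O(M)$, and a given atom carries the killing with probability $O(1/(NM))$.

*Step 3: the limiting data.* Order the blocks walk by walk, and give each block a time interval of length $1/N$. Mark the pairs $i<i'$ for which $Y_{i'}$ hits $\Lambda_i$. Each pair is marked with probability $N^{-2}$. Disjoint pairs are independent, and two pairs sharing an index are both marked with probability $O(N^{-4})$. By the Chen–Stein theorem [AGG89], the marked pairs converge to a unit-rate Poisson process of pairs of times.

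The killing times converge jointly to independent exponential variables of mean $K$. By Lemma 4.2, $\mathbf E|\Lambda|^2\lesssim(\mathbf E|\Lambda|)^2$. So by (5.1), the partial sums of $|\Lambda_i|/s_L$ converge uniformly to elapsed time.

*Step 4: erasing loops.* Run Wilson's algorithm block by block. Let $\kappa$ be the current branch. Let $\omega$ be the next block, stopped early if it is killed or hits the forest already built. Let $y$ be the earliest vertex of $\kappa$ visited by $\omega$, and let $\omega'$ be the part of $\omega$ from its first visit to $y$.

The usual update retains $\kappa$ up to $y$ and appends $\mathrm{LE}(\omega')$. We append $\mathrm{BLE}(\omega')$ instead. The probability of the discrete path $\omega$, together with its reason for stopping, depends only on its endpoints and its multiset of steps. By reversibility, this change preserves the transition law of the algorithm, and hence the law of its output.

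Assume properties 1–4. Let $\Lambda_i^\circ$ be the segment of $\Lambda_i$ formed by the vertices that $Y_i$ first visits in inner atoms. Suppose a block has no intersection with the current branch or forest through distant atoms, and is not killed. Then $\omega'$ starts in the first $M'$ atoms, and the only old vertices erased are ones that the previous block visited in its last $M'$ atoms.

By property 2, the vertices first visited by the core in inner or later atoms were not visited in the first $M'$ atoms of the block. They therefore have the same predecessors in $\mathrm{BLE}(\omega')$ and in $\Lambda_i$. The block thus contributes $\Lambda_i^\circ$, preceded and followed by pieces first visited in non-inner atoms. The next block does not erase any part of $\Lambda_i^\circ$ unless it does so through distant atoms.

Now suppose that block $i'$ meets the current branch or forest through distant atoms. By properties 2–4 and induction, the intersection lies in $\Lambda_i^\circ$, where $i$ is its unique partner. Conversely, by property 2, a marked pair $(i,i')$ gives such an intersection whenever the contribution of block $i$ is still present. The algorithm then erases back to block $i$ if that block is on the current branch, and attaches there if it is in the forest. Call these two blocks *exceptional*, and likewise the blocks in which killing occurs. Exceptional blocks take part in no further marked pair.

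It remains to bound the contributions of exceptional blocks, the pieces from non-inner atoms, and the sets $\Lambda_i\setminus\Lambda_i^\circ$. Each is made of segments $\mathrm{BLE}(S[s,s'])$. Here $s$ is a first visit to some vertex, counted from the start of a core or from $\tau_y$, and $s'$ is the first subsequent visit to another vertex. There are $O(n^3)$ choices per block. By reversibility and Lemma 4.2, with high probability every such segment has at most $Ca\Delta+L$ vertices, where $\Delta$ is the duration of $S[s,s']$.

The non-inner atoms have total duration $O(NM'L^2)=o(t_0)$ in probability. The number of exceptional blocks is tight, and the longest block has duration $O(b\log N)=o(t_0)$ in probability. All these contributions therefore have total length $o(s_L)$ in probability.

*Step 5: identification.* By Steps 3 and 4, the rescaled distances in $\mathcal F$ converge to those produced by the following rule. Grow each branch at unit speed until its killing time. At a Poisson pair $(s,s')$, reached at time $s'$:

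- if $s$ lies on the current branch, erase back to $s$;
- if $s$ lies on an earlier branch, attach there and start the next branch;
- otherwise, do nothing.

The resulting distances are almost surely continuous in the data, since all the times involved are distinct.

Exactly the same limit arises from Wilson's algorithm on the complete graph with loops on $n'$ vertices, with killing after a geometric number of steps of mean $K\sqrt{n'}$. There the positions are i.i.d., and their coincidences, rescaled by $\sqrt{n'}$, converge to the same Poisson process. That forest can also be coupled inside the UST of the complete graph, whose rescaled distances converge to those of the CRT [Ald91, Ald93].

By Step 1, the probability that the common limit does not connect all $m$ points tends to zero as $K\to\infty$. Letting $K\to\infty$ completes the proof. ∎

### 5.3. Conclusion

By Proposition 5.3, the rescaled subtree $\mathcal T_m$, with the empirical measure of $x_1,\dots,x_m$, converges in the GHP topology to the corresponding subtree of the CRT. Its rescaled total length is tight. Together with Proposition 5.2, this shows that for every $\varepsilon>0$ the number of balls of radius $\varepsilon s_L$ needed to cover $\mathcal T$ is tight.

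The empirical measures therefore approximate $\mathsf m$ in Prokhorov distance, in probability as $m\to\infty$, uniformly for large $L$. Using Proposition 5.2 again, $\mathcal T_m$ approximates $\mathcal T$ in GHP distance in the same sense. The corresponding approximation holds for the CRT, which is compact. Theorem 1.1 follows. ∎

## 6. Limitations

We determine $s_L$ only up to constant factors. We expect $s_L/(n^{1/2}(\log n)^{1/6})$ to converge, but proving this would require asymptotics for $u_k$, which our argument avoids computing.

Theorem 1.1 concerns the torus. Treating the boxes with free boundary considered in [MSS23] by this method would require a version of (R1) that holds up to the boundary.
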